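\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\low}[1]{[\![#1]\!]}

\parskip=\baselineskip

\begin{document}

\title{Steady Mach reflection and the von Neumann criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an oblique shock meeting a straight wall in steady supersonic flow.
Local theory allows Mach reflection but leaves the height of the Mach stem undetermined.
It is a long-standing problem to find that height, and to decide whether the stem first
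appears at the deflection angle $\theta_N$ given by von Neumann's criterion.

For the full polytropic Euler equations we prove that a shock followed by a weak expansion
wave has a \emph{global} Mach reflection for every angle $\theta$ slightly above $\theta_N$.
The same inflow also has a global regular reflection. Nearly flat Mach reflections with a
short stem do not exist for $\theta\le\theta_N$. As $\theta\downarrow\theta_N$, the height is
asymptotic to an explicit constant divided by $|\log(\theta-\theta_N)|$.

The reason is that the subsonic stream behind the stem has one exponentially growing mode
too many. The height must adjust until the expansion wave cancels it.
\end{abstract}

\section{Introduction}

\subsection{The stem height problem in steady reflection}

A wedge in a uniform supersonic stream sends an \emph{incident shock} towards a wall or plane
of symmetry. Let $M_0$ be the Mach number of the stream and $\theta$ the angle by which the
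shock deflects it. We call the regions ahead of and behind this shock $0$ and $1$.

Two patterns are common \cite{neumann,cf,bendor}. In \emph{regular reflection} (RR) the
incident shock extends to the wall, where a \emph{reflected shock} starts; behind that is
region $2$. In \emph{Mach reflection} (MR) the two shocks meet in a \emph{triple point} $T$
at height $h>0$, which is joined to the wall by the \emph{Mach stem}. A \emph{slip line}
leaves $T$. It separates region $2$ from the subsonic region $3$ behind the stem, which we
call the \emph{core}.

The shock relations at $T$ contain no length, so only the global flow can determine $h$.
How it does so is one of the unsolved problems listed in \cite{bendor-takayama}.
Successively better approximate models have been proposed
\cite{azevedo,li-bendor,mouton,gao-wu,bai-wu}, with a quasi-one-dimensional flow in the core.

\subsection{Trivial Mach reflection}

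Let $p_N$ be the pressure behind a normal shock in state $0$.

\begin{definition}
$(M_0,\theta_N)$ is a \emph{von Neumann point} if for $\theta=\theta_N$ there is a local RR
whose state $2$ is supersonic and has pressure $p_N$.
\end{definition}

Such points exist, for example for adiabatic exponent $1<\gamma\le3$ and all large $M_0$
(Lemma \ref{lem:exist}). At a von Neumann point we can insert a straight normal stem of any
height, with a slip line parallel to the wall. We call these piecewise constant flows
\emph{trivial MR}. Their Mach numbers $M_2>1>M_3$ define two constants:
\begin{equation}\label{eq:mu}
 \beta=\sqrt{1-M_3^2},\qquad
 \mu=\arctan\frac{M_3^2\sqrt{M_2^2-1}}{\beta M_2^2}\in\Big(0,\frac\pi2\Big).
\end{equation}

\subsection{The inflow problem}\label{sec:inflow}

In experiments a length scale is supplied by the expansion wave from the end of the wedge.
We model this in the quarter plane $x,y>0$, with the wall at $y=0$. The inflow at $x=0$ is
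state $0$ for $y<1$. For $y>1$ it is state $1$ followed by a Prandtl--Meyer wave running
towards the wall, with flow angle
\[ -\theta+\varepsilon\varphi(y-y_*),\qquad\varepsilon>0. \]
The profile $\varphi$ is nondecreasing, zero on $(-\infty,0]$, smooth on $(0,\infty)$ and
eventually constant. For small $y>0$ we take $\varphi(y)=y^n$ with an integer $n\ge4$.

The \emph{incoming flow} consists of the incident shock from $(0,1)$ and this simple wave.
The streamline from $(0,1)$ has the shape of a wedge with a rounded shoulder.

We fix $y_*>1$ so large that the first Mach line of the wave, its \emph{head}, crosses the
reflected shock of the RR at $\theta_N$. From there it continues to the wall as a Mach line
of state $2$. Let $L$ be the distance from the reflection point to the point of arrival.

A \emph{global} RR or MR is a piecewise $C^1$ weak solution in the whole quarter plane, with
compressive shocks and the pattern described above. It must satisfy the slip condition and
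coincide with the incoming flow in regions $0$ and $1$. No downstream data are prescribed.

\subsection{Transition}

The \emph{von Neumann criterion}, or mechanical equilibrium criterion
\cite{neumann,henderson}, states that steady MR becomes possible when $\theta$ exceeds
$\theta_N$. Measured stem heights do extrapolate to zero near that angle
\cite{hornung-robinson}. Since RR remains possible beyond $\theta_N$, \cite{hornung}
predicted a range of angles in which both patterns occur. The resulting hysteresis was
later seen in experiments \cite{chpoun} and computations \cite{ivanov}.

Rigorous results on global reflection mostly concern RR in self-similar potential flow
\cite{chen-feldman,elling}. For MR the closest work is that of S.~Chen, who proved stability
of three-shock configurations with region $2$ subsonic \cite{chen06} or supersonic
\cite{chen12}, and in pseudo-steady flow \cite{chen08}. Those results are local near $T$ and
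do not involve the stem height. We know of no earlier construction of a global steady MR
with curved shocks, and of no proved formula for $h$.

\subsection{Results}

Theorem \ref{th:main} shows, at every von Neumann point:
\begin{quote}
1. If the expansion wave is weak, then for every $\theta$ slightly above $\theta_N$ there is
a global MR, as well as a global RR.
\end{quote}
So the dual-solution range exists. Moreover its lower end is the predicted one:
\begin{quote}
2. For a wave of any strength, nearly flat MR with a short stem has $\theta>\theta_N$, and
\[ h\sim\frac{\mu L}{\beta\,|\log(\theta-\theta_N)|}\qquad(h\downarrow0). \]
\end{quote}
Thus the stem vanishes at $\theta_N$, but only logarithmically.

``Nearly flat'' is made precise in Definition \ref{def:flat}. In the second statement it is
required only up to a short distance past the arrival of the wave. What happens further
downstream, for example a sonic throat, does not affect the formula.

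The proof also explains the height. The core has a mode that grows like
$\exp(\mu x/\beta h)$. The mismatch $\theta-\theta_N$ excites it at $T$, and the wave excites
it with the opposite sign a distance $L$ later. The flow stays nearly flat only if the two
contributions cancel.

The result has limits. Existence is proved only for weak waves, which leave the core
subsonic; choked flows are not constructed. We do not exclude MR far from the trivial ones,
and we do not address uniqueness or dynamic stability.

\subsection{Other remarks}

The method comes from Elling's counterexamples to the sonic criterion \cite{elling}. He
linearizes at a piecewise constant reflection and reads off the Fredholm index from the
exponents of an operator pencil. The position of the reflection point then balances the
index. In his problem a corner exponent provides one free parameter. Here an exponent at
downstream infinity takes one away, and $h$ replaces it.

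The exponent $\mu$ is familiar from the linear theory of upstream influence in subsonic
layers \cite{tsien,lighthill}. Locating a shock by a solvability condition is the idea of
\cite{fang-xin} for nozzles. Lagrangian coordinates were used for Mach configurations in
\cite{chen06}. The RR in statement 1 is a supersonic wedge flow of a known kind
\cite{li-yu,czz}.

The new difficulty is that waves bounce infinitely often between the reflected shock and the
elliptic core, both near $T$ and at infinity. They have to be controlled uniformly in $h$,
and then to exponentially small accuracy.

\section{Steady Euler flow}

\subsection{Equations}

Let $\rho=1/V$ be the density, $p$ the pressure and $\vec v=(u,v)$ the velocity, with
$q=|\vec v|$ and $w=v/u$. The sound speed is $c=\sqrt{\gamma pV}$, where $\gamma>1$. The
equations are
\[
 \nabla\cdot(\rho\vec v)=0,\qquad \nabla\cdot(\rho\vec v\otimes\vec v)+\nabla p=0,\qquad
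 \nabla\cdot\Big(\rho\vec v\Big(\frac{q^2}2+\frac{c^2}{\gamma-1}\Big)\Big)=0 .
\]
In our flows $u>0$, and $q^2/2+c^2/(\gamma-1)$ has the same value everywhere. Hence a state
is determined by $p$, $w$ and the entropy $s$.

Define $\psi$ by $d\psi=\rho u\,dy-\rho v\,dx$ and $\psi=0$ on the wall. In the
\emph{Lagrangian coordinates} $(x,\psi)$ the equations are
\begin{equation}\label{eq:lag}
 p_\psi+v_x=0,\qquad w_\psi-\Big(\frac1{\rho u}\Big)_x=0,\qquad s_x=0 .
\end{equation}
We return to $(x,y)$ by integrating $dy=w\,dx+d\psi/\rho u$. A slip line is a line
$\psi=\text{const}$ across which $p$ and $w$ are continuous. At a horizontal state with Mach
number $M$, the linearization of \eqref{eq:lag} is
\begin{equation}\label{eq:lin}
 \rho u\,p_\psi+\gamma pM^2w_x=0,\qquad \rho u\,w_\psi+\frac{M^2-1}{\gamma pM^2}\,p_x=0 .
\end{equation}

\subsection{Shock conditions}

Parametrize a shock by $\psi$ and put $\lambda=(\gamma-1)/(\gamma+1)$. With $u,d$ for
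upstream and downstream, the Rankine--Hugoniot conditions give
\begin{equation}\label{eq:rh}
\begin{gathered}
 {[u]}=-[p]y',\qquad [v]=[p]x',\qquad y'=wx'+\frac1{\rho u}\ \text{ on both sides},\\
 \frac{V_d}{V_u}=\frac{p_u+\lambda p_d}{p_d+\lambda p_u},\qquad |[\vec v]|^2=-[p][V].
\end{gathered}
\end{equation}
We use three classical facts about polytropic shocks \cite{cf}. The downstream normal
velocity is subsonic. Where the downstream state is supersonic, the deflection has positive
derivative with respect to $p_d$. Near a normal shock, $p_d$, $s_d$ and $x'$ are smooth
functions of $w_d$, the first two even and the last odd.

At a von Neumann point \eqref{eq:rh} yields $u_1>u_2>c_2>c_1$. So the Mach lines of state $1$
advance in $x$, and for small $\varepsilon$ the incoming flow is globally defined.

\subsection{Shock polars}

The state ahead of the reflected shock depends on $\theta$ and on the angle $\vartheta$ by
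which the wave has turned the flow. Write the reflected polar near state $2$ as
$w=\mathcal W(p,\theta,\vartheta)$. We already know $\mathcal W_p>0$.

\begin{lemma}\label{lem:signs}
At a von Neumann point, $\mathcal W_\theta<0$ and $\mathcal W_\vartheta>0$.
\end{lemma}
\begin{proof}
Keep $p_2=p_N$ and raise $p_1$, either along the incident polar ($d\theta>0$) or along the
wave ($d\vartheta<0$). We must show $dw_2<0$.

Let $A_i=V_i/q_i$, and let $\theta'$ be the deflection in the reflected shock. By
\eqref{eq:rh} in axes aligned with $\vec v_2$, we have $q_1\cos\theta'=q_2+(p_N-p_1)A_2$. So
$dw_2$ is a negative multiple of $dE$, where
\[ E=q_2+(p_N-p_1)A_2-u_1 . \]
Now $-du_1=y'dp_1$, with $y'$ taken along the incident shock or the Mach line. Both have
$x'<0$, the reflected shock has $x'>0$, and $w_1<0$. Hence $y'>1/\rho_1u_1>A_2$. Bernoulli's
law gives
\[
 dE=(y'-A_2)\,dp_1-\Big(\frac{\gamma p_N}{\gamma-1}
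 -(p_N-p_1)\Big(1+\frac1{(\gamma-1)M_2^2}\Big)\Big)\frac{dV_2}{q_2}.
\]
The large bracket is positive since $M_2>1$. Thus $dE>0$ whenever $dV_2\le0$. Along the wave
that is always the case:
\[
 \frac{d\log V_2}{d\log p_1}=-\frac1\gamma+\frac{(1-\lambda^2)p_1p_N}{(p_1+\lambda p_N)(p_N+\lambda p_1)}
 \le-\frac1\gamma+\frac{1-\lambda}{1+\lambda}=0 .
\]
Along the incident polar, $E$ is a positive multiple of
$\Phi=(v_1^2-q_1^2\sin^2\theta')/(p_N-p_1)^2$. By \eqref{eq:rh} and
$A_0^2=(1-\lambda)V_0/(p_N+\lambda p_0)$,
\begin{equation}\label{eq:Phi}
 \Phi=\frac{A_0^2(p_1-p_0)^2}{(p_1+\lambda p_0)(p_N-p_1)}-\frac{(1-\lambda)V_1}{p_N+\lambda p_1}+A_2^2 .
\end{equation}
The first two terms have positive derivative, and so does the third in the remaining case
$dV_2>0$.
\end{proof}

\begin{lemma}\label{lem:exist}
If $1<\gamma\le3$, there is a von Neumann point for every sufficiently large $M_0$.
\end{lemma}
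\begin{proof}
We need a zero of \eqref{eq:Phi} with $M_2>1$. Normalize $\rho_0=u_0=1$, put $P=p_1/p_N$, and
consider the limit $p_0=0$. Then
\[
 \Phi=\frac P{1-P}-\frac\lambda{1+\lambda P}+\frac{V_2^2}{q_2^2},\qquad
 V_2=\frac{\lambda(P+\lambda)}{1+\lambda P},\qquad q_2^2=1-\frac{1-\lambda^2}\lambda V_2 ,
\]
and $M_2>1$ for $P<P_*=1-\lambda-\lambda^2$. Since $\lambda\le\frac12$,
\[
 \Phi(0)=-\frac{\lambda(1-\lambda)}{1-\lambda+\lambda^3}<0,\qquad
 \Phi(P_*)=\frac{(1-2\lambda)(1+\lambda)+\lambda^4}{\lambda(1+\lambda)^2(1-\lambda)}>0 .
\]
The sign change inside $(0,P_*)$ persists for small $p_0>0$.
\end{proof}

\section{Perturbations of trivial MR}

\subsection{Coordinate transform}

Fix a von Neumann point. For given $h$, let $T=(x_T,h)$ be on the incident shock, and set
\[
 \xi=\frac{x-x_T}{\beta h},\qquad \eta=\frac\psi{\rho_0u_0h},\qquad \zeta=\xi+i\eta .
\]
Then $T=i$ and the slip line is $\eta=1$. In regions $2$ and $3$ we use the unknowns
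\[
 F=\frac{\beta(p-p_N)}{\gamma p_NM_3^2}+iw,\qquad a=\im(e^{i\mu}F),\qquad b=\im(e^{-i\mu}F).
\]
A prime on $a$ or $b$ always denotes the $\xi$-derivative on the slip line.

Write the stem as $\xi=X(\eta)$, with $X(1)=0$. In the core we replace $\xi$ by
$\xi-X(\eta)$, which yields the fixed domain $\Omega=\{\xi>0,\ 0<\eta<1\}$. Both $X'$ and $s$
are smooth functions of $w_0(\eta)=\im F(i\eta)$. By \eqref{eq:lin} the core problem becomes
\begin{equation}\label{eq:core}
 \bar\partial F=\mathcal E(F,w_0)\,\partial_\xi F\ \text{ in }\Omega,\qquad
 \re F=Q(w_0)\ \text{ on the stem}.
\end{equation}
Here $\mathcal E$ is a smooth real $2\times2$ matrix with $\mathcal E(0,0)=0$, and
$Q(0)=Q'(0)=0$. We impose the slip condition by extending $F$ symmetrically,
$F(\bar\zeta)=\overline{F(\zeta)}$. The equations respect this symmetry, and $F(0)=0$.

In region $2$, \eqref{eq:lag} takes the form
\begin{equation}\label{eq:hyp}
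 \partial_\eta F+\mathcal A(F,s(\eta))\,\partial_\xi F=0 .
\end{equation}
At state $2$ the characteristics have slopes $d\xi/d\eta=\pm\kappa$. By \eqref{eq:mu} and
\eqref{eq:lin}, the ascending ones carry $a$ and the descending ones carry $b$. The trivial
reflected shock has slope $\sigma>\kappa$. Put
\[ \ell=\frac{\sigma-\kappa}{\sigma+\kappa}\in(0,1). \]
On the reflected shock $\Gamma$, the slope and $s$ are smooth functions of
$(a,\theta,\vartheta)$, and the polar can be written $b=B(a,\theta,\vartheta)$. Since
$\mathcal W_p>0$, its tangent in the $F$-plane makes an angle $\mu'\in(0,\pi/2)$ with the real
axis. Together with Lemma \ref{lem:signs} this gives, at the trivial flow,
\[
 K:=B_a=\frac{\sin(\mu'-\mu)}{\sin(\mu'+\mu)}\in(-1,1),\qquad B_\theta<0,\qquad B_\vartheta>0 .
\]
At $T$ we have $\vartheta=0$ and $F=Q(w_T)+iw_T$, where $w_T=w_0(1)$. By the implicit function
theorem the polar relation there is equivalent to
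\begin{equation}\label{eq:Theta}
 \theta=\Theta(w_T),\qquad \Theta(0)=\theta_N,\qquad \Theta'(0)=(1-K)\cos\mu/B_\theta<0 .
\end{equation}

\subsection{Linearization}

We will treat $h$ as given and $\theta$ as an unknown determined by \eqref{eq:Theta}. It is
then enough to match $a$ and $b'$ across the slip line.

In the linearized core, $G=\partial F$ is holomorphic and real on the wall and the stem. The
map
\[ \tau=\frac2\pi\log\cosh\frac{\pi\zeta}2 \]
takes $\Omega$ conformally to the strip $0<\im\tau<1$. Wall and stem form the lower side, and
$T$ goes to $-\infty$. On the slip line $t=\re\tau$ satisfies
\[ t=\frac2\pi\log\sinh\frac{\pi\xi}2,\qquad r:=\frac{d\xi}{dt}=\tanh\frac{\pi\xi}2 . \]
We regard functions of $\xi>0$ as functions of $t\in\R$, and conversely.

So $G$ solves the strip problem of Section \ref{sec:strip}, whose homogeneous solutions are
$e^{(\mu+k\pi)\tau}$, $k\in\mathbb Z$. The core responds to $b'$ with $a'=\cR b'$, where $\cR$
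is unitary on $L^2(dt)$. In the absence of the wave, region $2$ responds with $b'=Sa'$, where
\[ (Sf)(\xi)=K\ell f(\ell\xi). \]
We need norms in which the round trip $S\cR$ is a contraction.

\subsection{Weights}

Fix $\nu_-<\mu<\nu_+<\pi/2$ with $\ell\nu_+<\nu_-$ and $3\nu_->2\mu$. For small $\alpha>0$ and
large $\xi_0$, the \emph{standard weights} are
\begin{align*}
 \omega_h&=r^{-\alpha}(1+\alpha\xi)^{3/2}(1+h\xi)^{2\alpha}(h+h\xi)^{-\alpha}&&(0<h\le1),\\
 \omega^\nu&=r^{-\alpha}\exp\big(-\alpha\xi-(\nu-\alpha)(\xi-\xi_0)_+\big)&&(\nu=\mu/4\text{ or }\nu_-).
\end{align*}
The first serves for existence and the second for the height. We also use
$\hat\omega=r^\alpha\omega^{\nu_-}$. All of these, also after division by $1+\alpha\xi$, are
admissible in the sense of Section \ref{sec:strip}.

For a standard $\omega$ put $W=r\omega^2$ and
\[
 [f]_\omega=\|\omega\,\partial_tf\|_{L^2(dt)}=\|f'\|_{L^2(Wd\xi)},\qquad
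 \|f\|_\omega=[f]_\omega+\Big\|\frac{\omega f}{1+\xi}\Big\|_{L^2(dt)} .
\]
We write $\lesssim$ for inequalities with constants independent of $h$ and of the small
number $\delta$ below. If $\|f\|_\omega<\infty$, then
\begin{equation}\label{eq:hardy}
 \|f\|_\omega\lesssim[f]_\omega .
\end{equation}
This is Hardy's inequality: integrate from $t=-\infty$, except for $\omega_h$ on $\xi>1$, where
we integrate from $+\infty$. Sobolev's inequality on dyadic $\xi$-intervals gives
\[
 |f|\lesssim m\,\|f\|_{\omega_h},\qquad m(\xi)=\frac{(h+h\xi)^\alpha}{(1+\xi)(1+h\xi)^{2\alpha}} .
\]
The function $m$ is decreasing, with $m(\xi)\lesssim m(2\xi)$, $m\le1/(1+\xi)$ and
$\int_0^\infty m\lesssim1$.

\begin{proposition}\label{prop:loop}
Let $\bar K=(1+|K|)/2$. We can fix $\alpha$ and $\xi_0$ so that
\[
 \|K\ell^2(\cR f)'\circ j\|_{L^2(W)}\le\bar K[f]_\omega,\qquad
 \|\hat\omega\,S\cR f\|_{L^2(dt)}\le\bar K\|\hat\omega f\|_{L^2(dt)}
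\]
for all standard $\omega$ and all $j$ with $j(0)=0$ and $|j'-\ell|\le\alpha$.
\end{proposition}
\begin{proof}
Here $C$ is independent of $\alpha$ and $\xi_0$. Note that $\cR$ commutes with $\partial_t$.

For $\omega_h$ we have
\[
 \xi\,\partial_\xi\log W\le\frac{\pi\xi}{\sinh\pi\xi}+\frac{3\alpha\xi}{1+\alpha\xi}+4\alpha\le3+4\alpha .
\]
Changing variables bounds the first left-hand side by
$|K|\ell^2(\ell-\alpha)^{-2-2\alpha}[\cR f]_{\omega_h}$. As $|\partial_t\log\omega_h|\le C\alpha$,
Proposition \ref{prop:strip}(2) bounds this by $(|K|+C\alpha)[f]_{\omega_h}$.

For $\omega=\omega^\nu$ we have $W(\xi)\le(\xi/j)e^{-2\alpha(\xi-j)}W(j)$, and $\xi-j\ge j/C$.
So the same change of variables reduces the claim to
\begin{equation}\label{eq:gain}
 \|e^{-\alpha\xi/C}\omega\,\cR g\|_{L^2(dt)}\le(1+C\alpha)\|\omega g\|_{L^2(dt)} .
\end{equation}
Write $\omega=\min(\omega_1,\omega_2)$ with $\omega_1=r^{-\alpha}e^{-\alpha\xi}$ and
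$\omega_2=\omega_1e^{-(\nu-\alpha)(\xi-\xi_0)}$, and split $g$ at $\xi_0$. For the left part use
$\omega_1$, which is slowly varying. For the right part use $\omega_2$. With that weight $\cR$
is bounded independently of $\xi_0$, while $\sup e^{-\alpha\xi/C}\omega/\omega_2\to0$ as
$\xi_0\to\infty$. This proves \eqref{eq:gain}.

The same argument gives \eqref{eq:gain} for $\hat\omega$. Since $\hat\omega^2/r$ is decreasing
at rate at least $2\alpha$, the second inequality follows.
\end{proof}

\subsection{Subsonic region}

Cover $\overline\Omega\setminus\{T\}$ with bounded overlap by boxes of diameter comparable to
$\min(1,|\zeta-i|)$. Double those on the wall by reflection. The $H^k_\omega$ norm is the
$\ell^2$ sum of the $H^k$ norms on the boxes, rescaled to unit size and multiplied by
$\omega(\re\tau)$. On the stem it is defined likewise. For symmetric $F,R$ and even $R_0$, set
\begin{align*}
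 \nn F_\omega&=\|\nabla F\|_{H^{3/2}_{\omega/(1+\xi)}}+\|\partial_\xi\nabla F\|_{H^{1/2}_\omega(\xi>1)}
 +\|\partial_\xi F|_{\eta=1}\|_\omega,\\
 \|(R,R_0)\|_\omega&=\|R\|_{H^{3/2}_{\omega/(1+\xi)}}+\|\partial_\xi R\|_{H^{1/2}_\omega(\xi>1)}
 +\|R_0'\|_{H^1_\omega(\text{stem})} .
\end{align*}
If $\nn F_\omega$ is finite, then $\nabla F$ is H\"older continuous up to the boundary and
vanishes at $T$.

\begin{definition}\label{def:flat}
An MR is \emph{$\delta$-flat} if $|\theta-\theta_N|+\nn F_{\omega_h}\le\delta$ in its core. It is
\emph{$\delta$-flat up to $\xi_1$} if this holds with the norm restricted to $\xi<\xi_1$.
\end{definition}

\begin{proposition}\label{prop:core}
Let $\omega$ be standard.
\begin{enumerate}
\item The problem $\bar\partial F=R$ in $\Omega$, $\re F=R_0$ on the stem, $b'=f$ has a unique
symmetric solution with $\nn F_\omega<\infty$. It satisfies
\[
 \nn F_\omega\lesssim\|f\|_\omega+\|(R,R_0)\|_\omega,\qquad \|a'-\cR f\|_\omega\lesssim\|(R,R_0)\|_\omega .
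\]
\item If $|F(0)|+\nn F_{\omega_h}\lesssim\delta$ with $\delta$ small, then $|F|\lesssim\delta$, and the
right-hand sides of \eqref{eq:core} satisfy $\|(R,R_0)\|_\omega\lesssim\delta\nn F_\omega$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. For $G=\partial F$ the problem reads
\begin{equation}\label{eq:G}
\begin{gathered}
 \bar\partial G=\partial R,\qquad \im G=0\ \text{ (wall)},\qquad \im G=\im R-R_0'\ \text{ (stem)},\\
 \im(e^{-i\mu}(G+R))=f\ \text{ (slip line)} .
\end{gathered}
\end{equation}
The stem data are odd in $\eta$, so together with the wall data they are the trace of an $H^1$
function. The Dirichlet integral is conformally invariant. Hence Proposition
\ref{prop:strip}(1) with $k=1$ solves \eqref{eq:G} uniquely in $H^1_{\omega/(1+\xi)}$.

In each box the boundary is straight and carries a single condition; at $\zeta=0$ this is due
to the doubling. Local elliptic regularity therefore improves $H^1$ to $H^{3/2}$. We recover
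$F$ from $\partial F=G$, $\bar\partial F=R$ and $F(0)=R_0(0)$.

For the stronger weight on $\partial_\xi\nabla F$, let $\chi(\xi)$ be a cutoff that is $0$ for
$\xi<1$ and $1$ for $\xi>2$. Put
\[ Y=(1+\partial_\xi)^{-1}\partial_\xi(\chi\,\partial_\xi F), \]
where the inverse is convolution with $e^{-\xi}1_{\xi>0}$. Then $Y$ solves the strip problem in
the straight strip $0<\eta<1$. Its interior data are bounded in $H^{1/2}_\omega$ by what we have
shown. Its upper data are $(1+\partial_\xi)^{-1}(\chi f)'\in H^1_\omega$. So $Y$ is bounded in
$H^{3/2}_\omega$. Applying $1+\partial_\xi$ bounds $\partial_\xi^2F$ in $H^{1/2}_\omega$ and its trace
in $L^2_\omega$. The equation then bounds $\partial_\xi\partial_\eta F$.

The second estimate follows by linearity, since $a'=\cR f$ when $R$ and $R_0$ vanish.

2. As for $f$ above, Sobolev's inequality in $\xi$ gives
$\|\partial_\xi F(\xi,\cdot)\|_{L^2(d\eta)}\lesssim\delta m(\xi)$ for $\xi>1$. Hence $\partial_\xi F$ is
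$O(\delta m)$ in $H^{3/2}$ of each box there, and $|F|\lesssim\delta$.

Near $T$, the part of $w_0'$ in a box of size $d$ is $O(\delta d^\alpha)$ in $H^{1/2}$. These parts
are summable, so $\|w_0\|_{H^{3/2}(-1,1)}\lesssim\delta$. Thus $\mathcal E(F,w_0)$ is $O(\delta)$ in
$H^{3/2}$ of every rescaled box.

Now $H^{3/2}$ is an algebra that acts on $H^{1/2}$. This bounds $R$ and the first term of
\[ \partial_\xi R=\mathcal E\,\partial_\xi^2F+(\mathcal E_F\,\partial_\xi F)\,\partial_\xi F . \]
In the second term one factor is $O(\delta/(1+\xi))$, which makes up the difference of the two
weights. Finally $R_0'=Q'(w_0)w_0'$ with $Q'(0)=0$.
\end{proof}

\subsection{Kernel}

By Proposition \ref{prop:loop}, the homogeneous linearized problem has no nonzero solution
in the standard spaces. One appears when the weight crosses the exponent $\mu$. Let $G_f$ be
the solution of \eqref{eq:G} with $R=R_0=0$, and define
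\[
 G_*=e^{\mu\tau}+G_{f_*},\qquad f_*=(I-S\cR)^{-1}S\big(\sin2\mu\;e^{\mu t}\big).
\]
Since $\ell\mu<\nu_-$ and $\alpha<2\mu/\pi$, the Neumann series converges in
$\|\cdot\|_{\omega^{\nu_-}}$. So $G_*$ is continuous on $\overline\Omega$ and asymptotic to
$e^{\mu\tau}$ at infinity. By construction it satisfies $b'=Sa'$.

\begin{proposition}\label{prop:kernel}
$w_*:=\int_0^1G_*(i\eta)\,d\eta>0$.
\end{proposition}
\begin{proof}
Deform $K$ to $0$. Then $w_*$ varies continuously, and it is positive for $K=0$. So it suffices
to exclude $w_*=0$.

In that case $F=\int_0^\zeta G_*$ vanishes at $0$ and at $T$. It is real on the wall and imaginary
on the stem, and $b(\xi)=Ka(\ell\xi)$. Integrate $F^2\,d\zeta/\sinh\pi\zeta$ around $\Omega$, which
is allowed because $2\mu<\pi$. The wall and stem contributions are real. Since
$a^2-b^2=\sin2\mu\,\im F^2$, the imaginary part gives
\[
 \int_0^\infty\frac{a^2\,d\xi}{\sinh\pi\xi}=\int_0^\infty\frac{b^2\,d\xi}{\sinh\pi\xi}
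 =K^2\int_0^\infty\frac{a^2\,d\xi}{\ell\sinh(\pi\xi/\ell)}\le K^2\int_0^\infty\frac{a^2\,d\xi}{\sinh\pi\xi}.
\]
Hence $a=b=0$, so $F=0$. This contradicts the growth of $G_*$.
\end{proof}

\subsection{Supersonic region}

For a point of region $2$, let $z$ be the value of $\xi$ at which its descending characteristic
reaches the slip line. Let $j(z)$ be the foot of the ascending characteristic through the point
of $\Gamma$ with label $z$. Define
\[
 N_\omega^2=\int_\Gamma W(z)\Big(|\nabla^2\vartheta|+\frac{|\nabla\vartheta|}{1+z}\Big)^2dz .
\]
As long as the slope of $\Gamma$ is near $\sigma$, it crosses the wave where $h\xi$ is comparable
to $1$, and $|\nabla^k\vartheta|\lesssim\varepsilon h^k$ there for $k\le2$. Hence
$|\nabla\vartheta|\lesssim\varepsilon m$ and $N_{\omega_h}\lesssim\varepsilon$.

\begin{proposition}\label{prop:super}
Let $h$ and $\delta$ be small. Prescribe $a$ on the slip line, with
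\[ |\theta-\theta_N|+|a(0)|+\|a'\|_{\omega_h}+\varepsilon\lesssim\delta . \]
Then the free boundary problem for region $2$ has a unique global $C^1$ solution starting near
state $2$. It satisfies $|F|+|j'-\ell|\lesssim\delta$ and $|\nabla F|\lesssim\delta m(\xi)$. For every
standard $\omega$, $\|b'\|_\omega$ is finite and
\begin{equation}\label{eq:super}
 \|b''-K\ell^2a''\circ j\|_{L^2(W)}\lesssim\delta\|a'\|_\omega+N_\omega .
\end{equation}
The same holds on any part $z\le\xi_1$, with all norms restricted to it. There the bound on
$\varepsilon$ may be replaced by $|\nabla\vartheta|\lesssim\delta m$ on $\Gamma$.
\end{proposition}
\begin{proof}
Proposition \ref{prop:liyu} provides a local solution, so we need a priori bounds.

Let $d=(d_+,d_-)$ be the components of $\partial_\xi F$ in an eigenbasis of $\mathcal A$. Normalize
it so that $d=(\partial_\xi a,\partial_\xi b)$ at state $2$. Let $D_\pm$ be the $\eta$-derivatives
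along the characteristics. Differentiating \eqref{eq:hyp} in $\xi$ gives
\begin{equation}\label{eq:riccati}
 |D_\pm d_\pm|\lesssim(|d|+|s'|)|d|,\qquad
 |D_\pm\partial_\xi d_\pm|\lesssim(|d|+|s'|)(|\partial_\xi d|+|d|^2).
\end{equation}
No $s''$ occurs, because $s$ depends on $\eta$ alone.

\emph{First derivatives.} Assume for the moment that $|F|+|s-s_2|\lesssim\delta$ and
$|d|\lesssim\delta m(\xi)$. The shock relations give $|s'|\lesssim\delta m(\eta-1)$. Since
$\xi\gtrsim\eta-1$,
\begin{equation}\label{eq:small}
 |d|+|s'|\lesssim\delta m(\eta-1),
\end{equation}
whose integral in $\eta$ is $O(\delta)$. So the flow maps of the characteristics have derivative
$1+O(\delta)$, and $j'=\ell+O(\delta)$. Differentiating the boundary conditions yields
\begin{equation}\label{eq:bc}
\begin{aligned}
 (a',b')&=d+O(\delta)|d|&&\text{on the slip line},\\
 d_-&=K\ell\,d_++B_\vartheta\frac{d\vartheta}{dz}+O(\delta)(|d|+|\nabla\vartheta|)&&\text{on }\Gamma .
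\end{aligned}
\end{equation}
Trace $d_+$ back to the slip line and $d_-$ back to $\Gamma$. Along the way $\xi$ and $z$ do not
increase, and they decrease by at most a bounded factor. So $J=\sup|d|/m$ satisfies
\[ J\le C\big(\sup|a'|/m+\sup_\Gamma|\nabla\vartheta|/m\big)+O(\delta)J , \]
where $C$ does not depend on the constants in our assumption. Integrating along the slip line and
then vertically bounds $F$, and with it $s$. This closes the assumption and proves global
existence. The same tracing shows
\begin{equation}\label{eq:monotone}
 \sup_{z\le z_0}|d|\lesssim\sup_{\xi\le z_0}|a'|+\sup_{\Gamma\cap\{z\le z_0\}}|\nabla\vartheta|
 \qquad(z_0>0).
\end{equation}

\emph{Second derivatives.} First let $a$ be smooth and constant near $0$, so that the solution is
$C^2$ and constant near $T$. Work on a bounded range of $z$, and put
$H=|\partial_\xi d|+|d|/(1+\xi)$. One more differentiation of the boundary conditions gives
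\[
\begin{aligned}
 (a'',b'')&=\partial_\xi d+O(\delta H)&&\text{on the slip line},\\
 \partial_\xi d_-&=K\ell^2\partial_\xi d_++O\Big(\delta H+|\nabla^2\vartheta|+\frac{|\nabla\vartheta|}{1+z}\Big)&&\text{on }\Gamma .
\end{aligned}
\]
Let $I$ be the supremum of the $L^2(W(z)dz)$ norms of $H$ over $\Gamma$ and all horizontal lines.
Every standard weight has $W(z')\lesssim W(z)$ for $z\le z'\lesssim z$. By \eqref{eq:riccati},
\eqref{eq:small} and Minkowski's inequality, the change of $\partial_\xi d_\pm$ along the
characteristics is therefore $O(\delta I)$ in this norm. So is the change of $d_\pm$ divided by
$1+\xi$.

Tracing back as before gives $I\lesssim\|a'\|_\omega+N_\omega+\delta I$, and we absorb the last term.
Following one descending and then one ascending characteristic back from the slip line gives
\eqref{eq:super}. By \eqref{eq:hardy} we also obtain a bound for $\|b'\|_\omega$. General $a$ are
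handled by approximation in $\|a'\|_{\omega_h}$, continuous dependence and weak limits.

The last statement holds because we only traced backwards, and used $\varepsilon$ only to bound
$\nabla\vartheta$.
\end{proof}

\subsection{Stem height}

For a given MR, let $Z$ be the label $z$ of the point where the head of the wave meets $\Gamma$.

\begin{proposition}\label{prop:height}
There are $\delta,C_*>0$ with the following property. Fix any $\varepsilon>0$. Uniformly over all MR
that are $\delta$-flat up to $\xi_1=Z+h^{-1/2}$,
\begin{equation}\label{eq:law}
 \theta-\theta_N=(C_*+o(1))\,\varepsilon h^n\exp\Big(-\frac{\mu L}{\beta h}\Big)\qquad(h\downarrow0).
\end{equation}
\end{proposition}
\begin{proof}
Constants multiplying powers of $h$ may now depend on $\varepsilon$.

\emph{Localization.} $Z$ is comparable to $1/h$, and on $\Gamma$
\[ |\nabla^k\vartheta|\lesssim h^n(z-Z)_+^{n-k}\qquad(k\le2). \]
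So for small $h$ Proposition \ref{prop:super} applies on $z\le\xi_1$. Multiply $F$ in the core, and
with it $a$ and $b$, by a cutoff that drops from $1$ to $0$ on $[\xi_1-2,\xi_1-1]$. This changes
nothing for $\xi\le\xi_1-2$. Beyond that point it creates errors of at most polynomial size. With
a weight $e^{-\nu\xi}$ they are smaller than any power of $h$ times $e^{-\nu Z}$, so they are
covered by all bounds below.

\emph{Upper bound.} Let $\omega=\omega^\nu$. Then $N_\omega\lesssim h^ne^{-\nu Z}$. Proposition
\ref{prop:core} and \eqref{eq:hardy} give
\[
 \nn F_\omega\lesssim[b']_\omega+h^ne^{-\nu Z},\qquad
 \|a'-\cR b'\|_\omega\lesssim\delta[b']_\omega+h^ne^{-\nu Z}.
\]
Insert this into \eqref{eq:super} and use Proposition \ref{prop:loop}:
\[ [b']_\omega\le(\bar K+O(\delta))[b']_\omega+O(h^ne^{-\nu Z}). \]
Hence $\nn F_\omega\lesssim h^ne^{-\nu Z}$ for both $\nu=\nu_-$ and $\nu=\mu/4$. Define the increasing
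function
\[ \Psi(\xi)=h^{n-1}\min\big(e^{\nu_-(\xi-Z)},\,e^{\mu(\xi-Z)/3}\big). \]
Then $\nabla F$ is $O(r^\alpha\Psi)$ in $H^{3/2}$ of each box of the core. Since $F(0)=0$, we get
$|F|\lesssim\Psi$ and $|\theta-\theta_N|\lesssim\Psi(0)$. In region $2$, \eqref{eq:monotone} gives
$|d|\lesssim r^\alpha\Psi$, evaluated at $z$. Consequently
$|F|+|s-s_2|+|s'|\lesssim\Psi(z)$ there.

In particular, on $z\le Z$ the slopes of $\Gamma$ and of the characteristics differ from the trivial
ones by $O(h^{n-1})$. For trivial MR the distance from $T$ to the arrival of the head is affine
in $h$, with value $L$ at $h=0$. Therefore
\begin{equation}\label{eq:Z}
 Z=\frac L{\beta h}+Z_0+o(1)
\end{equation}
with a constant $Z_0$.

\emph{Nonlinear terms.} Put $\Lambda_0=h^ne^{-\mu Z}$. Call data for the strip problem
\emph{negligible} if their low norm (Section \ref{sec:strip}) with weight
$(1+|\xi-Z|)e^{-\mu\xi}$ is $o(\Lambda_0)$.

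Terms of size $r^\alpha(1+\xi)\Psi^2$ are negligible. Indeed $2\nu_->\mu>2\mu/3$, so their norm is
$O(h^{2n-3}e^{-\mu Z})$, and $n\ge4$. This covers all contributions of $R$ and $R_0$ to
\eqref{eq:G}.

In region $2$ we repeat the tracing of first derivatives. Now the $O(\delta)$ in \eqref{eq:bc}, the
integral of $|d|+|s'|$, and $j'-\ell$ are all $O(\min(\delta,(1+z)\Psi(z)))$. The result is
\[
 b'=K\ell\,a'\circ j+g+O\big(r^\alpha(1+\xi)\Psi^2+h^{n+1}(\xi-Z)_+^n\big),
\]
where
\[ g=C_1\varepsilon h^n(\xi-Z)_+^{n-1}. \]
The constant $C_1$ is positive because $B_\vartheta>0$. The error is negligible.

It remains to replace $j(\xi)$ by $\ell\xi$. Both are at most $\bar\ell\xi$, where
$\bar\ell=(1+\ell)/2$. The Cauchy--Schwarz inequality in $t$ and the bounds on $[a']_\omega$ give
\[
 |a'(j(\xi))-a'(\ell\xi)|\lesssim r^\alpha(1+\xi)\min(1,\Psi(\xi))^{1/2}\,\Psi(\bar\ell\xi).
\]
Multiply by $e^{-\mu\xi}$. On $[0,Z]$ the exponent is affine in $\xi$, with end values
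$-\frac32\nu_-Z$ and $-(\mu+\nu_-(1-\bar\ell))Z$. Beyond $Z$ it decreases. So this term is negligible
too.

Altogether $G=\partial F$ solves the strip problem with negligible data, except that on the upper
side
\[ \im(e^{-i\mu}G)=S\im(e^{i\mu}G)+g+\text{negligible}. \]

\emph{Crossing the exponent.} Let $G^\flat$ solve the same problem without the $S$ term, with weight
$\hat\omega$. Split the data by a cutoff near $t=0$. Apply Proposition \ref{prop:strip}(1) to the left
part and Proposition \ref{prop:strip}(3) to the right part. Since $g$ has norm $O(h^ne^{-\nu_+Z})$
with weight $e^{-\nu_+\xi}$, we find
\[ G^\flat=\Lambda e^{\mu\tau}+G',\qquad \low{G'}_{e^{-\nu_+\xi}}=o(\Lambda_0), \]
where
\[ \Lambda=-\int e^{-\mu t}g\,dt+o(\Lambda_0)=-(C_2+o(1))\,\varepsilon\Lambda_0,\qquad C_2>0 . \]
The difference $G-G^\flat$ is $G_f$, with
\[ f=(I-S\cR)^{-1}S\im(e^{i\mu}G^\flat) \]
by Proposition \ref{prop:loop}. Because $\ell\nu_+<\nu_-$, $S$ is bounded from $L^2(dt)$ with weight
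$e^{-\nu_+\xi}$ to $L^2(dt)$ with weight $\hat\omega$. Hence $f=\Lambda f_*+o(\Lambda_0)$ in the latter
space, and $G=\Lambda G_*+o(\Lambda_0)$ in $L^1$ of the stem. Thus
\[ w_T=\int_0^1\re(G-R)(i\eta)\,d\eta=\Lambda w_*+o(\Lambda_0). \]
Now Proposition \ref{prop:kernel}, \eqref{eq:Theta} and \eqref{eq:Z} give \eqref{eq:law}, with
$C_*=|\Theta'(0)|\,w_*C_2e^{-\mu Z_0}$.
\end{proof}

\begin{remark}
The sign of $\varepsilon$ was not used. If the head of the wave is compressive, short nearly flat
stems require $\theta<\theta_N$ instead. So the criterion depends on the shock being followed by an
expansion, as it is behind a wedge.
\end{remark}

\subsection{Perturbation}

\begin{theorem}\label{th:main}
Let $\gamma>1$, let $(M_0,\theta_N)$ be a von Neumann point, and fix $y_*$ and $\varphi$ as in Section
\ref{sec:inflow}. There are $\delta,\varepsilon_0>0$ such that the following hold.
\begin{enumerate}
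\item Let $0<\varepsilon\le\varepsilon_0$. For all $\theta$ sufficiently close to $\theta_N$ there is a
global RR. If in addition $\theta>\theta_N$, there is also a $\delta$-flat global MR, whose stem height
tends to $0$ as $\theta\downarrow\theta_N$.
\item Let $\varepsilon>0$. Every MR with sufficiently small $h$ that is $\delta$-flat up to $Z+h^{-1/2}$
has $\theta>\theta_N$ and satisfies \eqref{eq:law}. In particular
\[ h\,|\log(\theta-\theta_N)|\to\mu L/\beta\qquad(h\downarrow0). \]
\end{enumerate}
\end{theorem}
\begin{proof}
Part 2 is Proposition \ref{prop:height}, which also fixes $\delta$.

\emph{Mach reflection.} Given $\theta>\theta_N$, define $h_*$ by \eqref{eq:law} without the $o(1)$. Put
$\omega=\omega_{h_*}$. For $h\in[h_*/2,2h_*]$ the weights $\omega_h$ are uniformly equivalent to $\omega$.
Let $\mathcal K$ be the set of $(F,f,h)$ with $F$ symmetric, $\|f\|_\omega<\infty$ and
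\[ |F(0)|+\nn F_\omega\le C_3\delta_1,\qquad [f]_\omega\le\delta_1,\qquad h_*/2\le h\le2h_* . \]
It is convex. It is compact for locally uniform convergence of $F$, $\nabla F$ and $f$. Define a map
on $\mathcal K$ in three steps.
\begin{enumerate}
\item[(i)] Let $\hat F$ be the solution from Proposition \ref{prop:core}(1), with data $f$ and the
right-hand sides of \eqref{eq:core} evaluated at $F$. Put $\hat\theta=\Theta(\im\hat F(i))$.
\item[(ii)] Solve region $2$ by Proposition \ref{prop:super}, with angle $\hat\theta$, height $h$ and
$a=\im(e^{i\mu}\hat F)$. Let $\hat f$ be the resulting $b'$.
\item[(iii)] Let $\hat h$ be the point of $[h_*/2,2h_*]$ nearest to $h+\theta-\hat\theta$.
\end{enumerate}
By Propositions \ref{prop:loop}, \ref{prop:core} and \ref{prop:super},
\[
 |\hat F(0)|+\nn{\hat F}_\omega\le C\delta_1+O(\delta_1^2),\qquad
 [\hat f]_\omega\le\bar K\delta_1+O(\delta_1^2+\varepsilon),
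\]
with $C$ independent of $C_3$. Choose $C_3=2C$, then $\delta_1\ll\delta$, then $\varepsilon_0\ll\delta_1$.
Now $\mathcal K$ is mapped into itself. The map is continuous, since its values lie in a compact set
and each step has a unique solution. The Schauder--Tychonoff theorem yields a fixed point.

At a fixed point $F$ solves \eqref{eq:core}, and $a$ and $b'$ agree across the slip line. By
\eqref{eq:Theta}, $b$ agrees at $T$, hence everywhere. All states are close to those of trivial MR, so
the shocks are compressive and $\rho u$ is bounded above and below. Returning to $(x,y)$, we obtain a
$\delta$-flat global MR with angle $\hat\theta$ and height $h$.

If $h=h_*/2$, then part 2 gives $\hat\theta<\theta$ for small $h_*$, so $\hat h>h$. This is impossible,
and $h=2h_*$ is excluded in the same way. Thus $h$ is an interior point, and $\hat\theta=\theta$.

\emph{Regular reflection.} Take unscaled coordinates centred at the reflection point, and
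$m=(1+\xi)^{-1-\alpha}$. The wall condition is $a=-b$. Since $|K|<1$, it determines a corner state near
state $2$, and Proposition \ref{prop:liyu} applies.

Repeat the first-derivative estimate of Proposition \ref{prop:super}. Let $J_0$ be the supremum of
$|b'|/m$ on the wall. Tracing back gives $J\lesssim J_0+\varepsilon$. Tracing one full round trip gives
\[ J_0\le(|K|\ell^{-\alpha}+O(\delta))J_0+O(\delta J+\varepsilon). \]
Since $|K|\ell^{-\alpha}<1$, we get $J\lesssim\varepsilon$, and the solution is global.
\end{proof}

\section{Strips and angular domains}

This section puts two standard tools in the form used above.

\subsection{Operator pencil in a strip}\label{sec:strip}

In $0<\im\tau<1$, with $t=\re\tau$, consider the \emph{strip problem}
\[
 \bar\partial G=g_0,\qquad \im G=g_1\ \text{ on }\im\tau=0,\qquad \im(e^{-i\mu}G)=g\ \text{ on }\im\tau=1 .
\]
A weight $\omega(t)$ is \emph{admissible} if $-\partial_t\log\omega$ stays in a compact subinterval of
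$(\mu-\pi,\mu)$. Constants below depend only on that interval. Weighted Sobolev norms are $\ell^2$ sums
over unit squares.

The \emph{low norm} of the data is
$\|g_0\|_{L^2_\omega}+\|g_1\|_{H^{1/2}_\omega}+\|g\|_{L^2_\omega}$. We write $\low G_\omega$ for the
$H^1_\omega$ norm of $G$ on the lower half of the strip plus the $L^2_\omega$ norm of its upper trace.

\begin{proposition}\label{prop:strip}
Let $\omega$ be admissible.
\begin{enumerate}
\item For $k\ge1$, the map $G\mapsto(g_0,g_1,g)$ is an isomorphism from $H^k_\omega$ to
$H^{k-1}_\omega\times H^{k-1/2}_\omega\times H^{k-1/2}_\omega$. Its inverse does not depend on $\omega$, and
extends to a bounded map from the low norm to $\low\cdot_\omega$.
\item For $g_0=g_1=0$, let $\cR g$ be the upper trace of $\im(e^{i\mu}G)$. Then $\cR$ is a convolution,
bounded on $L^2_\omega$. If $|\partial_t\log\omega|\le\alpha'$ with $\alpha'$ small, then
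$\|\omega\cR g\|_{L^2}\le(1+C\alpha')\|\omega g\|_{L^2}$.
\item Let the data be supported in $t\ge-1$, and $\mu<\nu<\mu+\pi$. Then $G=\Lambda e^{\mu\tau}+G'$, where
$\low{G'}_{e^{-\nu t}}$ is bounded by their low norm with weight $e^{-\nu t}$, and
\[
 \Big|\Lambda+\int e^{-\mu t}g\,dt\Big|\lesssim\|e^{-\mu t}g_0\|_{L^1}+\|e^{-\mu t}g_1\|_{L^1}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
The Laplace transform $\hat g(z)=\int e^{-zt}g\,dt$ turns the problem into a pencil of ODE problems on
$(0,1)$, with determinant $\sin(z-\mu)$. An elliptic problem in a strip is an isomorphism with weight
$e^{-\nu t}$ if the pencil has no eigenvalue on $\re z=\nu$. Moving this line changes the solution by
the residues that are crossed. See \cite[Chapter 5]{kmr}; noninteger $k$ follow by interpolation.
For $g_0=g_1=0$ the solution is
\[ G(\tau)=\frac1{2\pi i}\int_{\re z=\nu}\frac{\hat g(z)\,e^{z\tau}}{\sin(z-\mu)}\,dz . \]
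This formula gives the extension to $g\in L^2$. The simple pole at $z=\mu$ gives part 3.

For general admissible $\omega$, cut the data into pieces of unit length. Estimate each with two
exponential weights, one on either side of the range of $-\partial_t\log\omega$, and sum by Schur's
test. For uniqueness, note that a homogeneous solution times $e^{-\mu\tau}$ is real on both sides. It
is therefore a Laurent series in $e^{\pi\tau}$, and the weight excludes every term.

The symbol of $\cR$ is $\sin(z+\mu)/\sin(z-\mu)$, which has modulus $1$ on the imaginary axis. Its
derivative is holomorphic for $\mu-\pi<\re z<\mu$ and decays exponentially in $\im z$. So the kernel
$\mathsf k$ of $\cR$ satisfies $|t\,\mathsf k(t)|\lesssim e^{\nu t}$ for each $\nu$ in that interval. The
kernel of $\omega\cR\omega^{-1}-\cR$ is $(\omega(t)/\omega(t')-1)\,\mathsf k(t-t')$, and Schur's test gives
part 2.
\end{proof}

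\subsection{Supersonic flow in an angle}

The following is the local theory of Li and Yu \cite{li-yu} for free boundary problems in an angular
domain, specialized to \eqref{eq:lag}. Their solvability condition at the vertex holds when the
product of the two reflection coefficients has modulus less than $1$. Here that product is close to
$KK_0$.

\begin{proposition}\label{prop:liyu}
Consider \eqref{eq:lag} between a fixed streamline and an unknown shock issuing from a point on it. Let
the upstream flow be $C^3$ and close to state $1$. On the streamline prescribe $a-K_0b$ as a $C^1$
function, where $K_0=0$ or $-1$. Suppose a state close to state $2$ satisfies this condition and the
shock relations at the vertex.

Then there is a unique local $C^1$ solution with that state at the vertex. It continues in $x$ as long
as it stays close to state $2$ and its first derivatives stay bounded. Under such bounds it depends
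continuously on the data, locally uniformly. It is $C^2$ if the data are $C^2$ and constant near the
vertex.
\end{proposition}

\end{document}
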